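# Minimal planar domains with two limit ends in $\mathbb R^2\times\mathbb S^1$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every properly embedded minimal surface of genus zero in $\mathbb R^2\times\mathbb S^1$ with more than one limit end is a Karcher–Meeks–Rosenberg toroidal half-plane layer. No symmetry, second period or curvature bound is assumed. In any finite genus, a surface with two limit ends has bounded curvature, and each limit end is asymptotic to such a layer.

## 1. Introduction

Normalize $\mathbb R^2\times\mathbb S^1$ as $N=\mathbb R^3/\pi\mathbb Ze_2$. We call $x_3$ the height, so the period is horizontal. Complete surfaces in $N$ are assumed connected and orientable, and $\widetilde M\subset\mathbb R^3$ denotes the lift of $M\subset N$. A *limit end* is a non-isolated point of the space of ends. A *Scherk end* is an end asymptotic to a flat half-cylinder.

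Pérez, Rodríguez and Traizet [PRT] state as an open problem the classification of properly embedded minimal surfaces of genus zero in $N$. With finite topology, the nonflat examples are helicoids and Karcher's saddle towers [MR2, PR, PT]. With infinite topology, there are examples with one limit end [MRT], and there is a three-parameter family with two limit ends. The latter consists of the toroidal half-plane layers, or *KMR examples* [Ka, MR1, PRT], divided by the period of their ends.

The best previous uniqueness theorem for this family assumes a second period.

**Theorem** [PRT]. *A properly embedded doubly periodic minimal surface with parallel ends and genus one in the quotient is a KMR example.*

In positive genus, a second period need not exist. Mazet [Ma] added one handle to a half-plane layer. Mazet and Traizet [MaT] then constructed surfaces with two limit ends of every finite genus, and quasi-periodic ones of infinite genus.

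We show that in genus zero the second period is automatic, and that every finite genus example has the asymptotic behaviour of Mazet's surfaces.

**Theorem A.** *A properly embedded minimal surface of genus zero in $N$ with more than one limit end is a KMR example.*

**Theorem B.** *Let $M\subset N$ be a properly embedded minimal surface of finite genus with more than one limit end. Then $M$ has exactly two limit ends, its other ends are parallel Scherk ends, and its curvature is bounded.*

*Rotate $M$ so that its Scherk ends are horizontal. For each limit end there is a KMR example $K$ with the following property. Whenever the heights $t_n$ diverge into that end, a subsequence of suitable horizontal translates of $M-t_ne_3$ converges smoothly to a translate of $K$.*

Theorem A is the counterpart in $N$ of the Meeks–Pérez–Ros characterization of Riemann's minimal examples [MPR2]. It reduces the problem of [PRT] to surfaces with exactly one limit end, a case that we do not treat.

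The proof has three parts.

1. Section 3 adapts the method of Collin, Kusner, Meeks and Rosenberg [CKMR] to show that, in any genus, there are at most two limit ends. For related results on ends of periodic surfaces, see [Me].
2. Section 4 proves a curvature estimate. It uses Colding–Minicozzi theory and the flux of connection loops, as in [MPR1]. Our lifts have infinite genus, so the finite genus theory applies only at small scales. A length–area argument supplies the global step.
3. Section 6 deforms the Gauss map by an integrable equation in complex time. This idea comes from [MPR2], which uses KdV. Here the Calogero–Degasperis–Fokas equation [CD, Fo] turns out to preserve Scherk ends. We integrate it by majorants and conclude with Liouville's theorem.

## 2. Weierstrass data

Fix $\ell>0$. For an open interval $I$, let $C_I=\{z\in\mathbb C/i\ell\mathbb Z:\operatorname{Re}z\in I\}$. Given a meromorphic function $g\not\equiv0$ on $C_I$, call its zeros and poles *punctures*, and put
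$$\Phi=\Big(\tfrac12(g^{-1}-g),\ \tfrac i2(g^{-1}+g),\ 1\Big)dz,\qquad X=\operatorname{Re}\int\Phi,\qquad x_3=\operatorname{Re}z .$$
We call $g$ **admissible on $I$** if:

- (i) all poles of $g$ and of $1/g$ are simple, with residue $\pm1$;
- (ii) all real periods of $\Phi$ lie in $\pi\mathbb Ze_2$;
- (iii) the map $X$ from the punctured cylinder to $N$ is injective.

The image $M$ is then properly embedded in the slab $\{x_3\in I\}$. Each puncture is a horizontal Scherk end, on which $x_1\to+\infty$ or $x_1\to-\infty$.

The flux of a closed curve is $\operatorname{Im}\oint\Phi$. Around a puncture, $\oint\Phi=(\pm\pi i,\pm\pi,0)$. A circle $\{\operatorname{Re}z=t\}$ has flux $(F_1,F_2,\ell)$, and $F_2$ does not depend on $t$. These curves generate the homology, which gives the following facts.

- **(F1)** A nonzero flux has length at least $\min(\ell,\pi)$.
- **(F2)** Every closed curve satisfies $\mathrm{flux}_2=(F_2/\ell)\,\mathrm{flux}_3$.
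- **(F3)** A closed curve in $\widetilde M$ with $|\mathrm{flux}_3|<\ell$ has flux in $2\pi\mathbb Ze_1$.

For (F3), note that the curve is homologous in $M$ to a sum of loops around punctures. Their number is even because the period vanishes.

Conformal invariance of the Dirichlet integral gives
$$\int_M\chi(x_3)|\nabla x_3|^2=\ell\int\chi(t)\,dt. \tag{1}$$

Every loop in the slab is homotopic to a loop far out in a level without punctures, so it has intersection number zero with $M$. Thus $M$ separates the slab.

Write $M^+=\{|g|<1\}$ and $M^-=\{|g|>1\}$. These sets are separated by the points with vertical tangent plane. Since $\operatorname{Im}\Phi_2-dx_1=\operatorname{Re}(g\,dz)$ and $\operatorname{Im}\Phi_2+dx_1=\operatorname{Re}(dz/g)$, we have
$$|\operatorname{Im}\Phi_2\mp dx_1|\le|dz|\quad\text{on }M^\pm. \tag{2}$$

## 3. The ends

Let $\Pi:N\to\mathbb R^2$ be the projection along $e_2$, and let $(r,\theta)$ be polar coordinates on $\mathbb R^2$.

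**Lemma 1.** *A properly embedded minimal surface $E\subset N$ with compact boundary has finitely many ends in each of the following cases.*

*(a) $\Pi(E)$ lies within bounded distance of a sector of angle less than $\pi$.*

*(b) Outside a compact set, $d(n\cdot x)=df+a\,d\log r+b\,d\theta$ on $E$. Here $f$ is a bounded function, $a,b$ are constants, and $n$ is a unit vector with $n\cdot e_2\ne0$.*

*Proof.* (a) There are two independent linear functions $\lambda_1,\lambda_2$ of $(x_1,x_3)$ which are comparable to $r$ on $E$ near infinity. The flux $\int_{\lambda_j=t}|\nabla\lambda_j|$ is constant for large $t$, and $|\nabla\lambda_1|^2+|\nabla\lambda_2|^2$ is bounded below. By the coarea formula, $E\cap\{r\le R\}$ has area $O(R)$. By monotonicity in unit balls, each end contributes at least a fixed multiple of $R$.

(b) Identify $\mathbb R^2$ with $n^\perp$ by projection along $e_2$, and use polar coordinates on $n^\perp$. This changes $\log r$ and $\theta$ only by bounded functions. Put $\tau=|\nabla(n\cdot x)|$, so that $\tau\le|\nabla f|+C/r$.

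On $E$, the Laplacians of $\log r$, $\theta$ and $f$ are $O(\tau/r^2)$, and $\Delta r^{-1/2}=(\frac14+O(\tau))r^{-5/2}$. Hence the proper function $u=\log r-f^2-r^{-1/2}$ satisfies
$$\Delta u\le-|\nabla f|^2-\tfrac18r^{-5/2}$$
for large $r$. By the divergence theorem, $|\nabla f|^2+r^{-5/2}$ is integrable near infinity and $\int_{u=t}|\nabla u|$ is bounded. Therefore $\int_{R\le r\le3R}|\nabla u|^2\le C$.

Since $|\nabla r|^2+\tau^2$ is bounded below, we have $r^{-2}\le C(|\nabla u|^2+|\nabla f|^2+r^{-3})$. So $E\cap\{R\le r\le3R\}$ has area $O(R^2)$.

Now take a point of $\widetilde E$ with $r=2R$, and its component in the ball of radius $cR$ about it, with $c$ small and fixed. This component has area at least $\pi c^2R^2$. On it $n\cdot x$ has bounded oscillation, so it projects to $N$ with bounded multiplicity. Each end therefore contributes at least a fixed multiple of $R^2$. ∎

The next lemma is essentially contained in [MR2].

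**Lemma 2.** *A properly embedded minimal annular end in $N$ of finite total curvature is either a Scherk end, or satisfies (b) and is mapped by $\Pi$ as a finite covering onto a neighbourhood of infinity.*

*Proof.* Use orthonormal coordinates $(Y,y)\in\mathbb C\times\mathbb R$, with $y=n\cdot x$ for the limit normal $n$. The end has meromorphic Weierstrass data $(G,\eta)$ on a disc with coordinate $\zeta$, where $G(0)=0$ and
$$2Y=\overline{\textstyle\int\eta}-\textstyle\int G^2\eta,\qquad y=\operatorname{Re}\int G\eta .$$
The form $\eta$ has a pole of order $d+1\ge1$. If $d=0$, the end is a Scherk end. Suppose $d\ge1$, so that $Y\sim c\,\bar\zeta^{-d}$.

If $n\perp e_2$, increasing $Y$ by the period $\pi e_2$ replaces $\zeta$ by $\zeta(1+o(1))$. It changes $y$ by $\operatorname{Re}\big(c'G(\zeta)(1+o(1))\big)$, which vanishes somewhere on each small circle. This contradicts embeddedness. So $n\cdot e_2\neq0$, and $\Pi$ is a covering of degree $d$ near infinity.

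Suppose $G\eta$ has a pole of order $l+1\ge2$. Then $l<d$. On two consecutive sheets of the covering, $y$ differs by $\operatorname{Re}\big(c''\zeta^{-l}(1+o(1))\big)$ with $c''\ne0$, which again forces a self-intersection. So the pole is at most simple, and (b) follows. ∎

**Proposition 3.** *A properly embedded minimal surface $M\subset N$ has at most two limit ends. Suppose it has two, and has finite genus. Then, after a rotation about $e_2$, all other ends are horizontal Scherk ends, and the limit ends are given by admissible functions on intervals $(T,\infty)$ and $(-\infty,-T)$. In genus zero, all of $M$ is given by a function admissible on $\mathbb R$.*

*Proof.* Let $e\ne e'$ be limit ends. By the strong halfspace theorem [HM], $\widetilde M$ is connected. Since $M$ is orientable, the period preserves the two sides of $\widetilde M$. So $M$ separates $N$ into closed regions $W_1,W_2$. Cut $M$ along a compact one-manifold $\gamma$ into connected pieces $E$ and $E'$ containing $e$ and $e'$ respectively.

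We use the standard barrier construction. Minimize area in $W_j$ in the mod 2 homology classes of a compact exhaustion of $E$, and pass to a limit. This gives a properly embedded, orientable, stable surface $\Sigma_j\subset W_j$ with boundary $\gamma$, such that $\Sigma_j\cup E$ bounds a region of $W_j$.

A component without boundary would be flat, which [HM] excludes. By [FC], $\Sigma_j$ has finite topology and finite total curvature. It therefore contains neither $E$ nor $E'$, and its interior misses $M$ by the maximum principle. Thus $\Sigma=\Sigma_1\cup\Sigma_2$ separates $E$ from $E'$. In particular $\Sigma$ is noncompact.

Suppose an end of $\Sigma$ is of the second kind in Lemma 2. Slide each distant point of $M$ in the direction $e_2$ until it first hits that end. The distance travelled is a smooth function bounded by $\pi$, so $M$ itself satisfies (b). This contradicts Lemma 1.

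Hence all ends of $\Sigma$ are Scherk ends. They cut $\{r\ge R\}$ into regions, each projecting within bounded distance of a sector. The angles, some possibly zero, add up to $2\pi$. The ends $e$ and $e'$ lie in different regions, and by Lemma 1(a) both angles are at least $\pi$. So both equal $\pi$ and all the others vanish. After a rotation,
$$x_3\text{ is bounded below on }E\text{ and bounded above on }E'. \tag{3}$$

By Lemma 1(a), a limit end cannot lie in two halfspaces with different inward normals. Each limit end thus determines a unit vector, and any two of these vectors are opposite. So there are at most two limit ends, and the direction in (3) does not depend on $\gamma$.

Now assume finite genus. Any other end is annular. We may choose $\gamma$ to put it in either $E$ or $E'$, so $x_3$ is bounded on it by (3). Then $x_1$ is a proper harmonic function on this annulus. Consequently the annulus is a punctured disc, $\Phi_3$ extends holomorphically, and $\Phi_1,\Phi_2$ have simple poles. This is a horizontal Scherk end, and its period is $\pm\pi e_2$ by embeddedness.

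Fill in these punctures. The resulting surface has two annular ends. A properly immersed minimal surface with boundary in a halfspace of $\mathbb R^3$ is parabolic [CKMR], so both ends are punctured discs. On the upper one, $x_3=-c\log|\zeta|$ plus a function harmonic at $0$, with $c\ge0$. Lemma 1(a) gives $c>0$. The lower end is similar.

Thus $\Phi_3=dz$ on two half-cylinders, or on a whole cylinder in genus zero. The Gauss map has zeros and poles there exactly at the Scherk ends, and their periods give (i). ∎

## 4. The curvature estimate

Write $|A|$ for the norm of the second fundamental form.

**Proposition 4.** *Given $\ell$ and $B$, there are $T$ and $C$ with the following property. If $g$ is admissible on $(-T,T)$ and $|F_2|\le B$, then $|A|\le C$ on $M\cap\{x_3=0\}$.*

We use three known results. In the first two, $\Sigma_n\subset\mathbb R^3$ are compact embedded minimal surfaces of genus zero through $0$. Their boundaries diverge, and their injectivity radii are bounded below on compact sets.

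- **(CM1)** If the injectivity radius at $0$ equals $1$, then a subsequence contains closed curves whose fluxes converge to a nonzero vector.
- **(CM2)** If the injectivity radius at $0$ and $|A|(0)$ both tend to infinity, then a subsequence converges to a foliation by parallel planes. The curvature is locally bounded away from the line through $0$ orthogonal to the planes.
- **(CM3)** There is a universal $\kappa>1$ with the following property. Let $\Sigma$ be a minimal surface, properly embedded in $B(x,2r_0)$, with injectivity radius at least $r_0$ in $B(x,r_0)$. Let $\rho\le r_0/\kappa$. Then each component of $\Sigma\cap B(x,\rho)$ is a disc, of diameter at most $\kappa\rho$ in the metric of $\Sigma$. If two different components meet $B(x,\rho/\kappa)$, then $|A|\le\kappa/\rho$ on $\Sigma\cap B(x,\rho/\kappa)$.

The first two rest on work of Colding–Minicozzi and Meeks–Pérez–Ros, and are contained in [MT, Theorems 1.3–1.5]. The third combines the chord-arc bound [CM08, Proposition 1.1] with the one-sided curvature estimate [CM04, Corollary 0.4].

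*Proof of Proposition 4.*

**Step 1: the injectivity radius.** There is $r_0=r_0(\ell)\in(0,1)$ such that the injectivity radius $\iota$ of $\widetilde M$ is at least $r_0$ at heights in $(-T+2,T-2)$.

Otherwise, take surfaces $M_n$ and points $p_n$ with $\iota(p_n)\to0$. Let $q_n$ maximize $(1-|q-p_n|)/\iota(q)$ on $\widetilde M_n\cap\overline B(p_n,1)$. This ball embeds in $N$, so the surface in it has genus zero. Rescale about $q_n$ by $1/\iota(q_n)$ and apply (CM1). At the original scale we obtain nonzero fluxes tending to zero, contrary to (F1).

**Step 2: blow-up sets.** Consider any sequence $M_n$ as in the proposition, with $T_n\to\infty$. Pass to a subsequence along which the area and $\sup|A|$ of $\widetilde M_n$ have limits in $[0,\infty]$ in every rational ball.

Let $Z$ be the set of points in every neighbourhood of which the area tends to infinity. Define $S$ in the same way for the curvature. Both sets are closed and periodic.

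*(a) $S\subset Z$.* Rescale about points of large curvature, by factors tending to infinity slowly enough that the curvature still diverges. By (CM2) the area ratios tend to infinity. Now use monotonicity.

*(b) $Z$ is a union of horizontal planes.* For compactly supported smooth functions $f(x_1,x_2)$ and $\chi(x_3)$, Green's formula gives
$$\int\chi\,\Delta_{M}f=\int f\,\chi''\,|\nabla x_3|^2. \tag{4}$$
Also $\Delta_Mf=\Delta_{\mathbb R^2}f+O(|D^2f|\,|\nabla x_3|^2)$. By (1), the integrals $\int_{\widetilde M_n}\chi\,\Delta_{\mathbb R^2}f$ stay bounded.

The difference of two concentric radial bump functions of equal mass is the Laplacian of a compactly supported function. So if the $\chi$-weighted area diverges for a wide bump, it diverges for an arbitrarily narrow bump with the same centre. This proves (b).

Fix a horizontal plane $P\subset Z$.

*(c) Over each compact simply connected domain in $P\setminus S$, both $\widetilde M_n^+$ and $\widetilde M_n^-$ contain graphs converging smoothly to $P$.*

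Near $x\in P\setminus S$, the surfaces consist of graphs of fixed size and bounded curvature. The number of these passing close to $x$ tends to infinity. By (1), we can choose two which pass within $o(1)$ of $x$ and on which $\int|\nabla x_3|^2=o(1)$. They converge to a disc in $P$.

The sheet immediately above the lower one also converges to this disc. It has the opposite orientation, since $M_n$ separates. The local curvature bounds and analytic continuation extend these two graphs along $P\setminus S$.

*(d) $S\cap P$ is discrete.* Suppose $0\in S\cap P$ is a limit of other points $p_k\in S\cap P$. Put $\rho_k=|p_k|$ and $p_k'=e_3\times p_k\in Z$. By (1), the average of $|\nabla x_3|^2$ over $\widetilde M_n\cap B(p_k',\rho_k/2)$ tends to zero as $n\to\infty$.

Choose $n_k\to\infty$ rapidly and apply (CM2) to $\rho_k^{-1}\widetilde M_{n_k}$. The singular line contains $0$ and $\lim p_k/\rho_k$, so it is horizontal and the limit planes are vertical. Then $|\nabla x_3|\to1$ near $\lim p_k'/\rho_k$, a contradiction.

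*(e) $S\cap P$ has at most one point modulo $\pi e_2$.* Otherwise there are inequivalent $p,q\in S\cap P$ with no point of $S$ between them. For small $\rho$ and large $n$, (CM3) shows that any two points of $\widetilde M_n\cap B(p,\rho)$ are joined by a path of length at most $\kappa^2\rho$. The same holds at $q$.

Using (c), travel over the segment from near $p$ to near $q$ in $\widetilde M_n^+$, return in $\widetilde M_n^-$, and close up with such paths. The flux of this loop is
$$\pm2e_3\times(q-p)+O(\rho)+o(1).$$
By (F3), $q-p\in\pi\mathbb Ze_2$, a contradiction.

**Step 3: a slab of definite thickness.** Put $\delta=r_0/(2\kappa^2)$. There is $L=L(r_0)$ such that
$$|\nabla x_3|\le L\operatorname{dist}(\cdot,P)+o(1) \tag{5}$$
at points of $\widetilde M_n$ whose horizontal distance from $S\cap P$ is at least $\delta$. The error is uniform on compact sets.

It suffices to check (5) at points close to $P$. Such a point lies on one of the graphs in (c), or on another component close to it. In the second case, (CM3) with $\rho=\delta/4$ bounds the curvature. That component therefore contains a graph of fixed size lying on one side of the first graph. Harnack's inequality and the gradient estimate for their difference give (5).

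Fix $h=h(r_0)>0$ with $2he^{6L}<\min(\delta,1/(4L))$. For large $n$ we obtain two properties.

- **(P1)** On any given compact set, $|\nabla x_3|<1/3$ at points within $2h$ of $P$ whose horizontal distance from $S\cap P$ is at least $\delta$.
- **(P2)** If $p\in S\cap P$, then the points of $M_n$ within $2h$ of $P$ and with $|x_1-x_1(p)|\le2$ are at uniformly bounded intrinsic distance from each other.

Property (P1) is immediate from (5). For (P2), take the horizontal segment from such a point towards the nearest lift of $p$. It has length less than $3$. Lift it to the surface, stopping at horizontal distance $\delta$ from $p$. By (5) and Gronwall's inequality, the lift exists, has bounded length and ends in $B(p,2\delta)$. By (CM3), $\widetilde M_n\cap B(p,2\delta)$ has intrinsic diameter at most $r_0$.

**Step 4: the sheets spiral.** Suppose the proposition is false. After horizontal translations, we have a sequence with $0\in S$. Let $P=\{x_3=0\}\subset Z$.

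Consider a region in which $M_n$ has no vertical tangent plane. A cycle $\sigma$ in this region has intersection numbers $i_\pm(\sigma)$ with $M_n^\pm$. They depend only on its homology class in the region, and $i_++i_-=0$. We claim that they are nonzero for the circle of radius $\delta$ about $0$ in $P$.

By (P1), the cylinder $\{x_1^2+x_2^2=\delta^2,\ |x_3|\le h\}$ meets $\widetilde M_n$ in disjoint curves which are local graphs $x_3=u(\varphi)$ over the angle. By (c), one of them stays within $o(1)$ of $P$ for more than a full turn.

If this curve closed up, it would bound a disc in $\widetilde M_n$ by (CM3). By Radó's theorem the disc would be a graph, converging to the flat disc. Then (CM3) would bound the curvature near $0$, which is false.

So $u(\varphi+2\pi)-u(\varphi)$ never vanishes; say it is positive. By properness, the curve runs from the bottom of the cylinder to the top as $\varphi$ increases. A curve running from top to bottom as $\varphi$ increases would cross it. Hence all curves joining the two boundary circles contribute to $i_+-i_-$ with the same sign, and the other curves contribute zero. This proves the claim.

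Let $\sigma_{s,t}=\{x_1=s,\ x_3=t\}\subset N$. The small circle is homologous to $\pm(\sigma_{1,0}-\sigma_{-1,0})$ within the region covered by (P1). Passing to a subsequence, and by symmetry, we may assume $i_\pm(\sigma_{1,0})\ne0$. Put
$$d_n=\sup\{d:\ |\nabla x_3|<1/2\text{ on }M_n\cap\{1\le x_1\le d,\ |x_3|\le h\}\}.$$
By (P1), $d_n\to\infty$. Moreover,
$$i_\pm(\sigma_{s,t})\ne0\qquad\text{for }1\le s<d_n,\ |t|\le h. \tag{6}$$
Almost every level curve of $M_n$ is compact, so $d_n<\infty$.

**Step 5: the sheets stay dense up to $x_1=d_n$.** Fix a nonnegative $\chi\in C_c^\infty(-h,h)$ with integral $1$. For almost every $s$, set
$$D(s)=\int_{M_n\cap\{x_1=s\}}\chi(x_3)|\nabla x_1|,\qquad E(s)=\int_{M_n\cap\{x_1=s\}}\chi(x_3)\frac{|\nabla x_3|^2}{|\nabla x_1|}.$$
For $1<s<d_n$, the slice $\{x_1=s\}$ meets every height in $[-h,h]$, by (6). Cauchy–Schwarz gives $D(s)E(s)\ge1$. By the coarea formula and (1), $\int E\le\ell$. Hence
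$$\int_1^{d_n}\frac{ds}{D(s)}\le\ell. \tag{7}$$

Identity (4) also holds on $M_n$ for $f=\psi(x_1)$ when $\psi'$ has compact support, because $f$ is then constant near each puncture. Normalizing $\psi(-\infty)=0$, it gives
$$\Big|\int\psi''D\,ds\Big|\le C_0\int|\psi'|\,ds,\qquad C_0=\ell\int|\chi''| .$$
So $D$ is $C_0$-Lipschitz. By (7), the oscillation of $\log D$ on $(1,d_n)$ is at most $C_0\ell$, and $\sup D\ge(d_n-1)/\ell$ there. Consequently $\inf_{(1,d_n)}D\to\infty$. In particular, the area of $M_n\cap\{d_n-1\le x_1\le d_n,\ |x_3|\le h\}$ tends to infinity.

**Step 6: a loop with too much flux.** Apply Steps 2 and 3 to the sequence $M_n-d_ne_1$. By Step 5, its area blow-up set contains a horizontal plane $P'$ at a height in $[-h,h]$.

By the definition of $d_n$, the translated surface has a point with $x_1=0$, $|x_3|\le h$ and $|\nabla x_3|\ge1/2$. By (P1), $P'$ must contain a curvature blow-up point with $|x_1|\le\delta$. Thus (P2) applies to $M_n$ both at $x_1=1$ and at $x_1=d_n-1$.

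Choose a generic $t\in(-h,h)$. By (6), the level curve at height $t$ contains an arc in $M_n^+$ and an arc in $M_n^-$, each joining $x_1=1$ to $x_1=d_n-1$. Their total length in the coordinate $z$ is at most $\ell$.

Go out along the first arc and return along the second. Close up with paths of bounded length, using (P2). By (2), the resulting loop has
$$\mathrm{flux}_2=2d_n+O(1),\qquad \mathrm{flux}_3=O(1).$$
This contradicts (F2). ∎

## 5. Compactness

We use the regular neighbourhood theorem [MR3]: a connected, properly embedded minimal surface in $\mathbb R^3$ with $|A|\le C$ has an embedded tubular neighbourhood whose radius depends only on $C$.

**Lemma 5.** *Let $g_n$ be admissible on $(-T_n,T_n)$, with $T_n\to\infty$ and with $\ell$ and $F_2$ fixed. Suppose the surfaces have embedded tubular neighbourhoods of a fixed radius. Then a subsequence converges, locally uniformly in the spherical metric, to a function admissible on $\mathbb R$ with the same $\ell$ and $F_2$.*

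*Proof.* We have $|A|=4\sqrt2\,|g||g'|/(1+|g|^2)^2$. By Proposition 4, $|g_n'|$ is locally bounded on $\{1/2<|g_n|<2\}$. If the family were not normal, Zalcman's lemma [Z] would give a nonconstant meromorphic function $G$ on $\mathbb C$ with $G'=0$ on $\{1/2<|G|<2\}$. This is impossible, so a subsequence converges to some $g$.

Suppose $g\equiv0$ or $g\equiv\infty$. By (i), there are eventually no punctures in $|\operatorname{Re}z|\le1$. On this annulus the conformal factor tends to infinity and the normal becomes vertical. Its lift therefore contains a graph over a disc of radius $10$, with gradient tending to zero.

This graph and its translate by $\pi e_2$ come arbitrarily close, so the tubular neighbourhood forces them to overlap. We obtain a closed curve in the annulus with period $\pi e_2$ and $\mathrm{flux}_3=o(1)$. The flux condition makes the curve null-homologous, which contradicts its nonzero period.

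Conditions (i) and (ii) now pass to the limit, by Hurwitz's theorem and convergence of the periods. The uniform tubular neighbourhoods give (iii). ∎

Let $\mathcal K$ be the set of functions admissible on $\mathbb R$ with given $\ell$ and $F_2$. It is invariant under translations of $z$. By Proposition 4, [MR3] and Lemma 5, it is compact. We record two consequences.

First, view $g\in\mathcal K$ as a periodic function on $\mathbb C$, and let $\Omega_\rho$ be the set of points at distance at least $\rho$ from all punctures. Compactness, translation invariance and Hurwitz's theorem give $\rho,C>0$, depending only on $\mathcal K$, such that
$$\text{distinct punctures are at least }4\rho\text{ apart},\qquad C^{-1}\le|g|\le C\ \text{ on }\Omega_{\rho/2}. \tag{8}$$

Second, consider
$$\widehat X=\big(e^{2(x_1+ix_2)},\,x_3\big)=\Big(\overline{\exp\textstyle\int dz/g}\,\cdot\exp\big(-\textstyle\int g\,dz\big),\ \operatorname{Re}z\Big).$$
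By (i), its first component extends across each puncture as a local diffeomorphism to the Riemann sphere $\widehat{\mathbb C}$. So whenever (i) and (ii) hold, $\widehat X:C_{\mathbb R}\to\widehat{\mathbb C}\times\mathbb R$ is an immersion. Once normalized at a base point, it depends continuously on $g$ in $C^1_{\rm loc}$.

For $g\in\mathcal K$, the tubular neighbourhood prevents two ends on the same side from having the same height. Hence **$\widehat X$ is an embedding for every $g\in\mathcal K$.**

## 6. The flow

**Theorem 6.** *Every nonconstant $g\in\mathcal K$ satisfies*
$$g'^2=g^4+a_3g^3+a_2g^2+a_1g+1 \tag{9}$$
*for some $a_1,a_2,a_3\in\mathbb C$.*

We use the equation $\partial_\tau g=V(g)$, where
$$V(g)=\Big(g''-\frac32\,\frac{g'^2-1}{g}-\frac12g^3\Big)'. \tag{10}$$
In terms of $\omega=\log g$, this is the Calogero–Degasperis–Fokas equation
$$\partial_\tau\omega=\omega'''-\tfrac12\omega'^3-3\cosh(2\omega)\,\omega'.$$
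The right side is odd in $\omega$, so
$$V(1/g)=-V(g)/g^2. \tag{11}$$

Let $\mathcal D$ be the derivation on differential expressions in $g$ which commutes with $d/dz$ and satisfies $\mathcal Dg=V(g)$. The formal solution with initial value $g$ is
$$g_\tau=\sum_{k\ge0}\frac{\tau^k}{k!}\,\mathcal D^kg .$$
Its coefficients are polynomials in $g^{\pm1},g',g'',\dots$. The key fact is that their apparent poles at the zeros of $g$ all cancel.

**Lemma 7.** *If $g(p)=0$ and $g'(p)=\pm1$, then every $\mathcal D^kg$ is holomorphic at $p$.*

*Proof.* Put $q=(g'^2-1)/g$ and $s=q'/g'$. Let $\mathcal R$ be the algebra of expressions generated by $g$, $q$, $1/g'$ and their $z$-derivatives. Every element of $\mathcal R$ is holomorphic at $p$, so it suffices to show that $\mathcal D\mathcal R\subset\mathcal R$.

Differentiating $gq=g'^2-1$ gives $2g''=q+gs$, and then $g'''=sg'+\frac12gs'$. Hence
$$\mathcal Dg=V(g)=\tfrac12(gs'-sg')-\tfrac32g^2g'\in\mathcal R. \tag{12}$$
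It follows that $\mathcal D(1/g')\in\mathcal R$.

Finally, $g\,\mathcal Dq=2g'V(g)'-qV(g)$. Substituting (12) and $2g''-q=gs$, we find that the right side is divisible by $g$, and
$$\mathcal Dq=g's''-\tfrac12qs'-\tfrac12s^2g'-6g'^3-\tfrac32sg^2g'\in\mathcal R.\qquad∎$$

By (11), the coefficients of $1/g_\tau$ are likewise holomorphic at the poles of $g$.

**Lemma 8.** *There is $\tau_1>0$ such that, for all $g\in\mathcal K$ and all complex $|\tau|<\tau_1$, the formal solution defines an element $g_\tau\in\mathcal K$. Each puncture moves holomorphically in $\tau$ and stays within $\rho$ of its initial position. No other punctures appear.*

*Proof.* **Convergence.** Write $g_\tau=g(1+f)$ with $f=\sum_{k\ge1}f_k\tau^k$, and set
$$a(\tau)=\sum_{k\ge1}\tau^k\sup_{\Omega_\rho}|f_k| .$$
Each coefficient is finite by (8). Let $\ll$ denote coefficientwise domination of power series in $\tau$.

At a zero $p$ of $g$, the function $(z-p)f_k$ is holomorphic on $|z-p|\le\rho$ by Lemma 7. The maximum principle gives $f\ll2a$ on the annulus $\rho/2\le|z-p|\le\rho$.

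At a pole, the same argument applies to $\tilde f=(1+f)^{-1}-1$ and gives $\tilde f\ll2a/(1-a)$. Inverting, we get $f\ll2a/(1-3a)$ on that annulus.

Thus $f\ll2a/(1-3a)$ on all of $\Omega_{\rho/2}$. Cauchy's estimates now give
$$f',\ f'',\ f'''\ll\frac{Ca}{1-3a}\quad\text{on }\Omega_\rho .$$
So the derivatives are controlled on the same domain that was used to define $a$.

The equation expresses $\partial_\tau f$ as a polynomial in $f,f',f'',f'''$ and $(1+f)^{-1}$. By (8), its coefficients are uniformly bounded on $\Omega_\rho$. Therefore $da/d\tau\ll\Psi(a)$, where $\Psi$ is a convergent power series with nonnegative coefficients depending only on $\mathcal K$. By induction on the coefficients, $a\ll b$, where $b'=\Psi(b)$ and $b(0)=0$.

Hence $f$ converges for $\tau$ in a fixed disc, with $|f|\le C|\tau|$ on $\Omega_\rho$. By the maximum principle, $g_\tau$ converges in the discs about the zeros, and $1/g_\tau$ converges in the discs about the poles. So $g_\tau$ is meromorphic on the cylinder, and it is within $C|\tau|$ of $g$ in the spherical metric. Rouché's theorem gives the assertions about punctures.

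**Admissibility.** By (10) and (11), both $\partial_\tau g_\tau\,dz$ and $\partial_\tau(1/g_\tau)\,dz$ are exact. So all periods of $\Phi$ along closed curves in $\Omega_\rho/i\ell\mathbb Z$ are independent of $\tau$. This preserves (i), (ii) and $F_2$.

Suppose (iii) fails for $(g_n)_{\tau_n}$, where $g_n\in\mathcal K$ and $\tau_n\to0$. Two points with the same image have the same height, which we translate to $0$. A subsequence of $g_n$, and hence of $(g_n)_{\tau_n}$, converges to some $g\in\mathcal K$.

The corresponding maps $\widehat X$ converge in $C^1$ to an embedding on the compact annulus $|\operatorname{Re}z|\le1$. They are therefore eventually injective there, a contradiction. ∎

*Proof of Theorem 6.* A solution holomorphic in $\tau$ is determined by its value at one time, through its Taylor series. The time $\tau_1$ is uniform on $\mathcal K$, so the monodromy theorem extends $g_\tau\in\mathcal K$ to all $\tau\in\mathbb C$.

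Lifted to $\mathbb C$, the punctures become entire functions $p_j(\tau)$, and distinct ones never meet. Lemma 8 and Cauchy's estimate give $|p_j'|\le\rho/\tau_1$ everywhere. By Liouville's theorem, each $p_j$ is affine. Two complex affine functions which never agree have the same slope. So all punctures move with one common velocity, which we write as $-c$.

At a zero $p$ of $g$, this says that $V(g)(p)=cg'(p)$. Hence $(V(g)-cg')/g$ is holomorphic at the zeros and, by (11), at the poles. It is bounded by (8) and the maximum principle, so it is a constant $\mu$. Thus
$$V(g)=cg'+\mu g,\qquad V(1/g)=c(1/g)'-\mu/g .$$
There is at least one puncture, since otherwise $g$ would be bounded, hence constant. Taking residues at that puncture gives $\mu=0$.

By (12), the equation $V(g)=cg'$ reads $(s/g)'=(3+2c/g^2)\,g'$. So $s=3g^2+2a_3g-2c$ for some constant $a_3$. Since $q'=sg'$, we get $q=g^3+a_3g^2-2cg+a_1$. Now $g'^2=1+gq$ is (9). ∎

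If the quartic in (9) has simple roots, then $g$ is an elliptic function of degree two. Otherwise (9) integrates by elementary functions. In that case $g$, having period $i\ell$, is a rational function of $e^{2\pi z/\ell}$, and has only finitely many punctures on the cylinder.

**Proof of Theorem A.** By Proposition 3, $M$ is given by a function $g$ admissible on $\mathbb R$, with infinitely many punctures. By Theorem 6, $g$ is elliptic.

A period of $g$ with nonzero real part induces a non-horizontal translation of $N$ preserving $M$. The quotient is a properly embedded doubly periodic minimal surface of genus one with parallel ends. By [PRT], it is a KMR example. ∎

## 7. Proof of Theorem B

Proposition 3 gives the assertions about the ends. The curvature is bounded far out on the two limit ends by Proposition 4. The rest of $M$ consists of a compact set and finitely many Scherk ends. So $M$ has bounded curvature, and hence an embedded tubular neighbourhood.

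Let $g$ describe the upper limit end; the lower one is treated in the same way. By Lemma 5, every sequence $g(\cdot+t_n)$ with $t_n\to\infty$ subconverges to an element of $\mathcal K$. We must show that these limits are elliptic and are translates of each other.

Write $\langle\cdot\rangle$ for the mean over a circle $\{\operatorname{Re}z=t\}$. By (i), $\langle g\rangle$ and $\langle1/g\rangle$ are independent of $t$ modulo $k=2\pi/\ell$. Let $\mathcal E$ be the set of elliptic members of $\mathcal K$ whose two means agree with those of $g$ modulo $k$.

**Claim.** *The gaps between consecutive heights of punctures are bounded for $g$, and are uniformly bounded on $\mathcal E$.*

Suppose not. After translation we have functions $g_n$ with punctures at heights $0$ and $L_n\to\infty$, and none in between. A subsequence converges to some $g_\infty\in\mathcal K$ with a puncture at height $0$ and none above.

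By Theorem 6, $g_\infty$ is a nonconstant rational function of $e^{-kz}$. Its limit $v$ as $\operatorname{Re}z\to\infty$ is neither $0$ nor $\infty$, by (9). Write $g_\infty-v\sim\alpha e^{-mkz}$ with $\alpha\ne0$.

Near $v$, equation (9) becomes $g_\infty'=-mk(g_\infty-v)(1+O(g_\infty-v))$. This equation is holomorphically linearizable, so $g_\infty$ has period $i\ell/m$. If $m>1$, two ends on the same side would have the same height. Hence $m=1$. The same reasoning applies to the limit of $g_n(\cdot+L_n)$ as $\operatorname{Re}z\to-\infty$.

On $1\le\operatorname{Re}z\le L_n-1$ we therefore have $\log g_n=c_n+f_n$, where $e^{c_n}\to v$ and
$$f_n=\sum_{j\ge1}\big(\alpha_{n,j}e^{-jkz}+\beta_{n,j}e^{jk(z-L_n)}\big),\qquad|\alpha_{n,j}|,\ |\beta_{n,j}|\le Ce^{jk}.$$
The coefficients $\alpha_{n,1}$ and $\beta_{n,1}$ have nonzero limits. On the middle circle $f_n=O(e^{-kL_n/2})$, so
$$\langle g_n\rangle\langle1/g_n\rangle-1=2\alpha_{n,1}\beta_{n,1}e^{-kL_n}+O(e^{-3kL_n/2}),$$
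which is nonzero for large $n$.

But the two means lie in fixed discrete sets, and they converge to $v$ and $1/v$. Their product is therefore eventually equal to $1$. This contradiction proves the claim.

It follows that all limits of $g(\cdot+t)$ lie in $\mathcal E$, and that $\mathcal E$ is compact. So the set $\mathcal Q\subset\mathbb C^3$ of coefficient vectors $(a_1,a_2,a_3)$ of members of $\mathcal E$ is compact.

The set $\mathcal Q$ is also complex analytic. To see this, take $g_0\in\mathcal E$, with quartic $Q_0$. A level circle without punctures defines a cycle on the curve $y^2=Q_0(x)$, and hence on $y^2=Q(x)$ for nearby $Q$. Impose the three holomorphic conditions that
$$\oint x^j\,\frac{dx}{y},\qquad j=-1,0,1,$$
keep their values.

A nearby solution $Q$ of these conditions gives an elliptic function close to $g_0$. It has period $i\ell$ and the same means, and it satisfies (i) and (ii). It satisfies (iii) as well: by periodicity, injectivity of $\widehat X$ need only be checked on a compact annulus, where it is an open condition.

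Conversely, a degree two elliptic function is determined up to translation by its quartic. By compactness of $\mathcal E$ and discreteness of the means, every point of $\mathcal Q$ near $Q_0$ satisfies the three conditions.

A compact analytic subset of $\mathbb C^3$ is finite. The set of limits of $g(\cdot+t)$ as $t\to\infty$ is connected, so all these limits have the same quartic. They are therefore translates of one elliptic function, whose surface is a KMR example by Theorem A. ∎
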